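\documentclass[12pt,letterpaper]{article}
\usepackage{amsmath,amssymb,theorem,cite}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newenvironment{Proof}{\medskip\par\noindent{\bf Proof:\,}\,}{{\mbox{\,$\blacksquare$}\par}\medskip}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\ind}[1]{\mathbf{1}\left[#1\right]}
\DeclareMathOperator{\rank}{rank}
\allowdisplaybreaks

\begin{document}

\title{Secret Sharing of Long Secrets for General Access Structures with Information Ratio $O(2^{0.339n})$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace*{-1.2cm}

\begin{abstract}
We consider the problem of sharing a long secret among $n$ parties under an arbitrary access structure. We investigate the worst-case information ratio, which is the size of the largest share divided by the size of the secret. The best known upper bound is $2^{0.496n+o(n)}$, and linear schemes whose secret is a single field element require $2^{n/2-o(n)}$. We show that every access structure has a perfect linear scheme with information ratio $O(2^{0.339n})$, over every finite field, for a secret of $2^{O(n)}$ field elements. For the achievability, we introduce sandwich rules, which select a set between any two nested subsets of $m$ points. A rule has two costs $R$ and $C$, which are the dimensions needed to recover the selected set linearly from either side. We prove that any one rule gives information ratio $O((R+C)^{n/m})$ for all access structures. We then construct a rule with $R+C\leq 2^{0.339m}$ by letting the larger set choose the coordinates on which it is copied. For the converse, we prove that every rule has $RC\geq(3/2)^m$, so the best exponent of this method lies between $0.292$ and $0.339$. As a corollary, the rank method cannot prove lower bounds above $O(n2^{0.339n})$ for monotone span programs, although most functions require size $2^{n/2-o(n)}$.
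\end{abstract}

\section{Introduction}

Secret sharing was introduced by Shamir \cite{Shamir} and Blakley \cite{Blakley} for threshold access structures, and was extended to general access structures by Ito, Saito and Nishizeki \cite{ISN}. A dealer distributes shares of a secret among $n$ parties. Every authorized set of parties must be able to recover the secret, and every other set must learn nothing about it. Any monotone family of authorized sets can be realized by sharing the secret separately within each of these sets, but the shares may then be $2^{n-o(n)}$ times longer than the secret. The central question of the area is how far this ratio can be reduced in the worst case.

The first improvement of the exponent is due to Liu and Vaikuntanathan \cite{LV}, who obtained $2^{0.994n}$. The exponent was then lowered to $0.892$ in \cite{ABFNP}, to $0.637$ in \cite{ABNP}, and to $\log_2(3/2)\approx0.585$ by Applebaum and Nir \cite{AN}. Recently, Nir \cite{Nir} gave a linear scheme with at most $2^{\lceil n/2\rceil-1}+1$ field elements per share, and a nonlinear scheme with share size $2^{0.496n+o(n)}$. The first of these bounds is tight: over a fixed finite field, almost all access structures require shares of size $2^{n/2-o(n)}$ in every linear scheme for one field element \cite{BGW,Nir}. For unrestricted schemes, the lower bound $\Omega(n/\log n)$ of Csirmaz \cite{Csirmaz} was recently raised to $\Omega(n)$ \cite{Williamson}.

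The counting argument behind the $2^{n/2}$ bound fails when the secret is long, and long secrets are known to help in special cases. They reduce the cost of conditional disclosure of secrets \cite{AARV}, and they give constant information ratio for $d$-uniform access structures with fixed $d$ \cite{AA}. These results are related to the amortized branching programs of Potechin \cite{Potechin}. In the other direction, Khazaei \cite{Khazaei} used the rank bounds of Pitassi and Robere \cite{PR} to show that linear schemes for long secrets, also called multi-linear schemes, need information ratio $2^{\Omega(n)}$ in the worst case. To our knowledge, the best upper bounds for general access structures and long secrets have been those obtained by sharing each symbol separately. This leaves the following question: can long secrets take the worst-case exponent below $1/2$ for linear schemes, and below $0.496$ for any scheme?

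In this paper, we answer both parts affirmatively, with exponent $0.339$. We reduce the design of a scheme to a problem that does not involve the access structure. Given nested sets $A\subseteq B$, one must select a set $P$ with $A\subseteq P\subseteq B$, in such a way that $P$ can be recovered from $A$ and a short vector that depends on $B$, and also from $B$ and a short vector that depends on $A$. We merge these two descriptions of $P$ by an anticommutator, in which the unwanted terms of one description cancel those of the other. The merged description gives a scheme for every access structure. We then construct a good selection rule, and prove a lower bound for all rules. Our scheme needs a long secret, and we do not determine the optimal exponent.

We use several earlier ideas. We describe schemes by a matrix identity in the manner of Razborov \cite{Razborov} and G\'al \cite{Gal}. As in \cite{Potechin,AARV,AA}, the secret is indexed by all Boolean functions on a domain. Here, the domain has constant size, so the length of the secret is only singly exponential in $n$. Random covering families were used for secret sharing in \cite{AN}. Our use of Vandermonde vectors for short lists follows the local coloring bound of index coding \cite{SDL}.

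\section{System Model}

An access structure on the parties $[n]=\{1,\dots,n\}$ is a family $\Gamma$ of subsets of $[n]$ that is closed under supersets, with $\emptyset\notin\Gamma$ and $[n]\in\Gamma$. A secret $S$ is uniform over $\F^L$, where $\F$ is a finite field. Party $i$ receives a share $X_i$, and we write $X_A=(X_i)_{i\in A}$. A perfect scheme for $\Gamma$ satisfies the decodability constraint
\begin{align}\label{decodability}
H(S|X_A)=0,\qquad A\in\Gamma,
\end{align}
and the privacy constraint
\begin{align}\label{privacy}
I(S;X_B)=0,\qquad B\notin\Gamma.
\end{align}
The scheme is linear if the secret and the shares are linear functions of a uniform random vector over $\F$. Its information ratio is $\max_i H(X_i)/H(S)$.

Our schemes are built from the following object. We write $\ind{\cdot}$ for the indicator of an event, and we call $(A,B)$ a nested pair if $A\subseteq B$.

\begin{definition}[Sandwich rule]\label{def_rule}
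A sandwich rule on $m$ points assigns to every nested pair $A\subseteq B\subseteq[m]$ a set $P(A,B)$ with $A\subseteq P(A,B)\subseteq B$. The rule has cost $(R,C)$ over a field $\F$ if there are vectors $u(A),\beta(B,P)\in\F^R$ and $\alpha(A,P),v(B)\in\F^C$ such that, for every nested pair $(A,B)$ and every $P\subseteq[m]$,
\begin{align}
u(A)^T\beta(B,P)&=\ind{P(A,B)=P},\label{cost_R}\\
\alpha(A,P)^Tv(B)&=\ind{P(A,B)=P}.\label{cost_C}
\end{align}
\end{definition}

Nothing is required of these inner products when $A\not\subseteq B$. We also use rules on a pair of families $(\cA,\cB)$, for which the definition is restricted to nested pairs with $A\in\cA$ and $B\in\cB$. Padding with zeros increases $R$ or $C$, so we may specify costs by upper bounds.

\section{Main Results and Discussions}

Our first result turns one rule into schemes for all access structures.

\begin{theorem}[From rules to schemes]\label{Thm1}
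Suppose that a sandwich rule on $m$ points has cost $(R,C)$ over a finite field $\F$, and let $\ell=\lceil n/m\rceil$. Then, every access structure on $n$ parties has a perfect linear scheme over $\F$ with $L=2^{2^m\ell}$ and information ratio at most
\begin{align}
2^{m+1}(R+C)^{\ell}.
\end{align}
\end{theorem}

The proof of Theorem~\ref{Thm1} is in Section~\ref{sec_scheme}. For fixed $m$, the exponent of the resulting scheme is $\frac1m\log_2(R+C)$. Our second result provides a rule for which this quantity is small.

\begin{theorem}[Existence of a good rule]\label{Thm2}
There are absolute constants $m$ and $b$, and a sandwich rule on $m$ points, whose cost over every field with at least $2^b$ elements satisfies
\begin{align}
R+C\leq 2^{0.339m}.
\end{align}
\end{theorem}

The proof of Theorem~\ref{Thm2} is in Sections~\ref{sec_fixed} and \ref{sec_all}. Together, the two theorems give our main bound.

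\begin{corollary}[General access structures]\label{cor_main}
Over every finite field, every access structure on $n$ parties has a perfect linear scheme with a secret of $2^{O(n)}$ field elements and information ratio $O(2^{0.339n})$. The implied constants are absolute.
\end{corollary}

\begin{Proof}
Apply Theorems~\ref{Thm1} and \ref{Thm2} over the extension of degree $b$ of the given field. The ratio is at most $2^{m+1}2^{0.339(n+m)}$. A scheme that is linear over the extension is linear over the given field, with the same ratio and a secret of $b\,2^{2^m\lceil n/m\rceil}$ elements.
\end{Proof}

Any longer secret can be padded and cut into pieces of this length, which at most doubles the ratio. In view of the lower bound in \cite{BGW,Nir}, Corollary~\ref{cor_main} shows that, for almost all access structures, long secrets reduce the ratio of linear schemes by a factor of at least $2^{0.161n-o(n)}$.

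The construction also limits the rank method \cite{Razborov,Gal,PR}. Let $W$ be a matrix with rows indexed by $A\in\Gamma$ and columns indexed by $B\notin\Gamma$. Let $W_i$ be its submatrix with $i\in A$ and $i\notin B$. The method bounds the size of a monotone span program for $\Gamma$ from below by $\rank W/\max_i\rank W_i$.

\begin{corollary}[Limit of the rank method]\label{cor_rank}
For every $\Gamma$, every field, and every such matrix $W$,
\begin{align}
\rank W\leq O(n2^{0.339n})\max_i\rank W_i.
\end{align}
\end{corollary}

\begin{Proof}
Extending the field does not change ranks, so we may assume that Theorem~\ref{Thm2} applies. Section~\ref{sec_scheme} constructs, over any field, matrices satisfying \eqref{support} and \eqref{identity} with $c_i\leq O(2^{0.339n})L$. By \eqref{identity}, $W\otimes I_L$ is the sum over $i$ of the block matrices with blocks $W(A,B)U_i(A)V_i(B)$. By \eqref{support}, the $i$th of these is obtained from $W_i\otimes I_{c_i}$ by multiplications on the left and on the right. Hence, $L\rank W\leq\sum_ic_i\rank W_i$. The use of this inequality for long secrets is due to \cite{Khazaei}.
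\end{Proof}

Our last result is a converse for sandwich rules.

\begin{theorem}[Lower bound for rules]\label{Thm3}
Over every field, the cost of every sandwich rule on $m$ points satisfies $RC\geq(3/2)^m$.
\end{theorem}

The proof of Theorem~\ref{Thm3} is in Section~\ref{sec_converse}. It applies to rules only, and not to all secret sharing schemes.

\section{Achievability Proof}

We begin with an example that explains the design. The proofs do not depend on it.

\subsection{Motivating Example: Copying Each Set on a Part of the Coordinates}

Fix a set $Z\subseteq[m]$, and consider the rule
\begin{align}\label{split}
P(A,B)=(B\cap Z)\cup(A\setminus Z).
\end{align}
Take $u(A)$ to be the unit vector indexed by $A\setminus Z$, and $v(B)$ to be the unit vector indexed by $B\cap Z$. For $|Z|=m/2$, this gives $R=C=2^{m/2}$. Theorem~\ref{Thm1} then gives the exponent $\frac12+\frac1m$, which approaches that of the linear scheme in \cite{Nir}.

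There are two ways to improve on this. First, only nested pairs matter. If the sizes of the sets are known, then $A$ leaves only a short list of candidates for $B\cap Z$, and $v(B)$ only needs to distinguish the members of each list. For example, let $A$ and $B$ have densities $0.28$ and $0.72$ in both halves. The lists on both sides then have size about $e^{0.2406m}$.

Second, $Z$ may depend on $B$. If $Z$ is chosen from a small family so that $B$ is denser inside $Z$ than outside, then both lists become shorter. The price is that $u(A)$ needs a separate part for each member of the family. On the other side, the identity of $Z$ is simply included in the list of candidates. For the same densities, the rule in Section~\ref{sec_fixed} has costs of about $e^{0.2359m}$ and $e^{0.2331m}$, including this price.

In this improved rule, the vectors in \eqref{cost_R} and \eqref{cost_C} are organized in unrelated ways. The first step of the general scheme is to merge any two such descriptions.

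\subsection{Achievable Scheme for an Arbitrary Rule}\label{sec_scheme}

In this section, we prove Theorem~\ref{Thm1}. Let $r=R+C$ and $L_0=2^{2^m}$.

\begin{lemma}[Cancellation lemma]\label{lemma_cancel}
There are matrices $\hat u(A)\in\F^{L_0\times rL_0}$, $M_P\in\F^{rL_0\times rL_0}$ and $\hat v(B)\in\F^{rL_0\times L_0}$, for $A,P,B\subseteq[m]$, such that for every nested pair $(A,B)$ and every $P$,
\begin{align}\label{merged}
\hat u(A)\,M_P\,\hat v(B)=\ind{P(A,B)=P}I_{L_0}.
\end{align}
\end{lemma}

\begin{Proof}
Consider the exterior algebra over $\F$ with one generator $e_P$ for each $P\subseteq[m]$. It has dimension $L_0$. Let $\xi_P$ be left multiplication by $e_P$. Let $\partial_P$ be the contraction that maps $e_P\wedge\omega$ to $\omega$ and $\omega$ to $0$, for every monomial $\omega$ that does not contain $e_P$. These operators satisfy the standard relation
\begin{align}\label{car}
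\partial_Q\xi_P+\xi_P\partial_Q=\ind{Q=P}I_{L_0}.
\end{align}
Define $M_P=I_r\otimes\xi_P$ and
\begin{align}
\hat u(A)=\begin{bmatrix}\sum_Q\alpha(A,Q)^T\otimes\partial_Q&\quad u(A)^T\otimes I_{L_0}\end{bmatrix},\qquad
\hat v(B)=\begin{bmatrix}v(B)\otimes I_{L_0}\\[1mm] \sum_Q\beta(B,Q)\otimes\partial_Q\end{bmatrix}.
\end{align}
For a nested pair, with $P^*=P(A,B)$, we have
\begin{align}
\hat u(A)M_P\hat v(B)&=\sum_Q\alpha(A,Q)^Tv(B)\,\partial_Q\xi_P+\sum_Qu(A)^T\beta(B,Q)\,\xi_P\partial_Q\\
&=\partial_{P^*}\xi_P+\xi_P\partial_{P^*},\label{two_terms}
\end{align}
where \eqref{two_terms} follows from \eqref{cost_R} and \eqref{cost_C}. Now, \eqref{car} gives \eqref{merged}.
\end{Proof}

We may assume that $n=m\ell$, by adding parties that have no effect on authorization and discarding their shares at the end. Divide the parties into $\ell$ groups of size $m$. For $A\subseteq[n]$, let $A_l$ be its part in group $l$, regarded as a subset of $[m]$. Let $L=L_0^\ell$.

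We say that a matrix-valued function $T(A,B)$ has \emph{width} $c$ if $T(A,B)=Y(A)Y'(B)$ for some matrices $Y(A)$ with $c$ columns and $Y'(B)$ with $c$ rows. Widths add under sums and multiply under tensor products. The next lemma is the only place in the construction where the monotonicity of $\Gamma$ is used.

\begin{lemma}[Decomposition of the identity]\label{lemma_decomp}
There are functions $T_1,\dots,T_\ell$ of $A\in\Gamma$ and $B\notin\Gamma$, each of width $4r^\ell L$, such that
\begin{align}
\sum_{l=1}^{\ell}T_l(A,B)=I_L,\qquad\text{and}\qquad T_l(A,B)=0\ \text{ whenever }A_l\subseteq B_l.
\end{align}
\end{lemma}

\begin{Proof}
Define
\begin{align}
\hat U(A)=\bigotimes_{l=1}^{\ell}\hat u(A_l),\qquad \hat V(B)=\bigotimes_{l=1}^{\ell}\hat v(B_l),\qquad
M^-=\sum_{P\notin\Gamma}\bigotimes_{l=1}^{\ell}M_{P_l},\qquad M^+=\sum_{P\in\Gamma}\bigotimes_{l=1}^{\ell}M_{P_l},
\end{align}
and let $G^{\pm}(A,B)=\hat U(A)M^{\pm}\hat V(B)$. We treat the three terms of
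\begin{align}\label{three}
I_L=G^-+G^++(I_L-G^--G^+)
\end{align}
separately. Each time, we use the following identity for square matrices $E_1,\dots,E_\ell$:
\begin{align}\label{telescope}
I-\bigotimes_{l=1}^{\ell}E_l=\sum_{l=1}^{\ell}E_1\otimes\cdots\otimes E_{l-1}\otimes(I-E_l)\otimes I\otimes\cdots\otimes I.
\end{align}

For the first term in \eqref{three}, let $\Pi(A_l)$ be a projection onto the span of the columns of all $\hat v(D)$ with $A_l\subseteq D\subseteq[m]$. Then,
\begin{align}
(I-\Pi(A_l))\,\hat v(B_l)&=0\qquad\text{if }A_l\subseteq B_l,\label{proj1}\\
\hat u(A_l)M_{P_l}\Pi(A_l)&=0\qquad\text{if }A_l\not\subseteq P_l,\label{proj2}
\end{align}
where \eqref{proj2} follows from \eqref{merged} and $A_l\subseteq P(A_l,D)$. If $A\in\Gamma$ and $P\notin\Gamma$, then $A_l\not\subseteq P_l$ for some $l$. Hence, $\hat U(A)M^-\bigotimes_l\Pi(A_l)=0$, and
\begin{align}
G^-(A,B)=\hat U(A)M^-\Big(I-\bigotimes_l\Pi(A_l)\Big)\hat V(B).
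\end{align}
Expand the middle factor by \eqref{telescope}. The $l$th summand is a function of $A$ multiplied by $\hat V(B)$, so it has width $r^\ell L$. By \eqref{proj1}, it vanishes when $A_l\subseteq B_l$.

For the second term, let $\Pi'(B_l)$ be a projection, acting on row vectors, onto the span of the rows of all $\hat u(D)$ with $D\subseteq B_l$. In the same way,
\begin{align}
\hat u(A_l)(I-\Pi'(B_l))&=0\qquad\text{if }A_l\subseteq B_l,\\
\Pi'(B_l)M_{P_l}\hat v(B_l)&=0\qquad\text{if }P_l\not\subseteq B_l.
\end{align}
If $B\notin\Gamma$ and $P\in\Gamma$, then $P_l\not\subseteq B_l$ for some $l$. Hence,
\begin{align}
G^+(A,B)=\hat U(A)\Big(I-\bigotimes_l\Pi'(B_l)\Big)M^+\hat V(B).
\end{align}
After expansion by \eqref{telescope}, the $l$th summand again has width $r^\ell L$ and vanishes when $A_l\subseteq B_l$.

For the third term, we have $G^-+G^+=\bigotimes_lg_l$, where
\begin{align}
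g_l=\hat u(A_l)\Big(\sum_{P\subseteq[m]}M_P\Big)\hat v(B_l).
\end{align}
By \eqref{merged}, $g_l=I_{L_0}$ when $A_l\subseteq B_l$. Therefore, the $l$th summand of \eqref{telescope} with $E_l=g_l$ vanishes in this case. Since $g_l$ has width $rL_0$ and $I_{L_0}$ has width $L_0$, this summand has width $(r+1)r^{l-1}L\leq2r^\ell L$.

Let $T_l$ be the sum of the three $l$th summands.
\end{Proof}

We now distribute $T_l$ among the parties of group $l$. Write $T_l(A,B)=Y_l(A)Y'_l(B)$. Since $T_l$ vanishes unless $A_l\setminus B_l$ is nonempty,
\begin{align}\label{distribute}
T_l(A,B)=\sum_{D\subseteq[m]}\ \sum_{i\in D}\Big(\ind{A_l=D}Y_l(A)\Big)\Big(\ind{i\text{ is the least element of }D\setminus B_l}Y'_l(B)\Big).
\end{align}
In the term $(D,i)$, the left factor is zero if $i\notin A_l$, and the right factor is zero if $i\in B_l$. Each $i$ occurs with $2^{m-1}$ sets $D$. By concatenating the factors that belong to each party $i\in[n]$, we obtain matrices $U_i(A)\in\F^{L\times c_i}$ and $V_i(B)\in\F^{c_i\times L}$, with $c_i\leq2^{m+1}r^\ell L$, such that
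\begin{align}\label{support}
U_i(A)=0\ \text{ if }i\notin A,\qquad V_i(B)=0\ \text{ if }i\in B,
\end{align}
and
\begin{align}\label{identity}
\sum_{i=1}^nU_i(A)V_i(B)=I_L,\qquad A\in\Gamma,\ B\notin\Gamma.
\end{align}
The scheme is as follows.
\begin{enumerate}
\item \emph{Initialization:} The dealer chooses vectors $s_B\in\F^L$, one for each $B\notin\Gamma$, uniformly subject to $\sum_Bs_B=S$. Since $S$ is uniform, these vectors are independent and uniform.
\item \emph{Shares:} Party $i$ receives $X_i=\sum_{B\notin\Gamma}V_i(B)s_B$.
\end{enumerate}

\paragraph{Decodability:} For $A\in\Gamma$, \eqref{support} and \eqref{identity} give $\sum_{i\in A}U_i(A)X_i=\sum_Bs_B=S$. Thus, \eqref{decodability} holds.

\paragraph{Privacy:} For $B\notin\Gamma$, \eqref{support} shows that $X_B$ is a function of the vectors $s_{B'}$ with $B'\neq B$. The secret is independent of these vectors, because it contains the uniform summand $s_B$. Thus, \eqref{privacy} holds.

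\paragraph{Information Ratio:} The share $X_i$ consists of $c_i\leq2^{m+1}r^\ell L$ field elements, and the secret consists of $L$ field elements. This completes the proof of Theorem~\ref{Thm1}.

\subsection{Rules for Sets of Fixed Sizes}\label{sec_fixed}

We first collect some operations on rules. The conditions \eqref{cost_R} and \eqref{cost_C} involve different vectors, so parts 2 and 4 below can be applied to $R$ and to $C$ separately.

\begin{lemma}[Operations on rules]\label{lemma_ops}
\mbox{}
\begin{enumerate}
\item If rules on disjoint ground sets are applied side by side, then their costs multiply coordinatewise.
\item If $\cA$ and $\cB$ are partitioned into classes, and a rule is given on each pair of classes, then the cost of the combined rule is at most the sum of their costs.
\item If $P(A,B)$ has cost $(R,C)$, then the rule $P(B^c,A^c)^c$ on the complemented families has cost $(C,R)$.
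\item Let $|\F|\geq\max\{|\cA|,|\cB|\}$. Suppose that $P(A,B)$ is determined by $A$ and a value $\psi(B)$, and that for each $A\in\cA$, the function $\psi$ takes at most $N$ values on the supersets of $A$ in $\cB$. Then, we can take $C=N$. Symmetrically, if $P(A,B)$ is determined by $B$ and $\psi(A)$, and $\psi$ takes at most $N$ values on the subsets in $\cA$ of each $B\in\cB$, then we can take $R=N$.
\end{enumerate}
\end{lemma}

\begin{Proof}
For part 1, take tensor products of the vectors. For part 2, concatenate the vectors over all pairs of classes, using zero for a set that is not in the relevant class. For part 3, exchange \eqref{cost_R} and \eqref{cost_C}.

For part 4, identify the values of $\psi$ with distinct elements of $\F$, and let $v(B)=(1,\psi(B),\dots,\psi(B)^{N-1})^T$. For fixed $A$, the distinct vectors $v(B)$ with $B\supseteq A$ are at most $N$ Vandermonde vectors, and hence are linearly independent. Since $\ind{P(A,B)=P}$ depends on $B$ only through $\psi(B)$, it is a linear functional of $v(B)$ on these vectors. This functional is $\alpha(A,P)$. The other case is symmetric.
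\end{Proof}

For the rest of this section, the ground set is a block of $b\geq2$ points and $|\F|\geq2^b$. The families are all sets $A$ of size $a$ and all sets $B$ of size $w$, where $a\leq w$. By part 3 of Lemma~\ref{lemma_ops}, it suffices to consider the case
\begin{align}\label{wlog}
a+w\geq b.
\end{align}
Then, $x=w/b$ lies in $[\frac12,1]$. We use three rules.

\paragraph{Rule 1:} Take $P=B$. Then, $R=1$. By \eqref{wlog}, each $A$ has $\binom{b-a}{b-w}\leq\binom{w}{b-w}$ supersets of size $w$. The last number counts the ways to write $b$ as an ordered sum of $w$ ones and twos. The number of all such sums, of any length, is a Fibonacci number that is at most $\varphi^b$, where $\varphi=\frac{1+\sqrt5}{2}$. Hence, Rule 1 has cost $(1,\varphi^b)$.

\paragraph{Rule 2:} Take $P=A$. This rule has cost $(2^b,1)$.

\paragraph{Rule 3:} Use \eqref{split} with a set $Z$ that depends on $B$. To state its cost, let
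\begin{align}
h(y,z)=(y+z)\ln(y+z)-y\ln y-z\ln z,
\end{align}
with $0\ln0=0$. Let $k_x=0.35(1-x)$ and $j_x=0.565x$, and define
\begin{align}
\eta(x)&=h(k_x,1-x-k_x)+h(j_x,x-j_x),\\
\rho(x)&=h(k_x+j_x,1-k_x-j_x)+(x-j_x)\ln2-\eta(x),\\
\kappa(x)&=h(k_x,x-k_x)+h(j_x,1-k_x-j_x)-\eta(x).
\end{align}

\begin{lemma}[Cost of Rule 3]\label{lemma_rule3}
There is an absolute constant $c_0$ such that, under \eqref{wlog}, some rule has cost $\left(b^{c_0}e^{b\rho(x)},\,b^{c_0}e^{b\kappa(x)}\right)$.
\end{lemma}

\begin{Proof}
Let $k=\lfloor bk_x\rfloor$ and $j=\lfloor bj_x\rfloor$. We say that $Z$ \emph{fits} $B$ if $|Z\setminus B|=k$ and $|Z\cap B|=j$. A uniformly random set of size $k+j$ fits a given $B$ with probability
\begin{align}
\theta=\binom{b-w}{k}\binom{w}{j}\Big/\binom{b}{k+j}.
\end{align}
Draw $K=\lceil2b/\theta\rceil\leq3b/\theta$ independent random sets $Z_1,\dots,Z_K$ of this size. The probability that some $B$ is fitted by none of them is at most $2^be^{-2b}\leq\frac14$.

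For a set $A$, let $N(A)$ be the number of pairs $(t,Y)$ with $Y\subseteq Z_t\setminus A$ and $|Y|=k$. Then,
\begin{align}
\mathbb{E}[N(A)]&=K\binom{b-a}{k}\frac{\binom{b-k}{j}}{\binom{b}{k+j}}\label{expect}\\
&\leq3b\,\frac{\binom{w}{k}\binom{b-k}{j}}{\binom{b-w}{k}\binom{w}{j}}=:\bar N,\label{Nbar}
\end{align}
where \eqref{expect} follows by summing over $t$ and over the $k$-subsets $Y$ of $A^c$, and \eqref{Nbar} follows from \eqref{wlog} and $K\leq3b/\theta$.

Call the sequence $Z_1,\dots,Z_K$ \emph{good for $A$} if every $B$ is fitted by one of its members and $N(A)\leq4\bar N$. By Markov's inequality, the sequence is good for a given $A$ with probability at least $\frac12$. Now, draw $b+1$ independent sequences. The probability that some $A$ has no good sequence is at most $2^b2^{-b-1}<1$. Hence, we can fix $b+1$ sequences such that every $A$ has a good one. Partition the sets $A$ into at most $b+1$ classes according to their first good sequence.

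Consider one class and its sequence. Let $t(B)$ be the first index such that $Z_{t(B)}$ fits $B$, and define $P(A,B)$ by \eqref{split} with $Z=Z_{t(B)}$. We bound the two costs separately.

For $C$, the set $P(A,B)$ is determined by $A$ and $\psi(B)=(t(B),Z_{t(B)}\setminus B)$. If $B\supseteq A$, then $\psi(B)$ is one of the pairs counted by $N(A)$. Part 4 of Lemma~\ref{lemma_ops} gives $C\leq4\bar N$.

For $R$, partition the sets $B$ according to $t(B)$. When $t(B)=t$, the set $P(A,B)$ is determined by $B$ and $A\setminus Z_t$. For $A\subseteq B$, the latter is a subset of $B\setminus Z_t$, which has $w-j$ elements. Parts 2 and 4 of Lemma~\ref{lemma_ops} give $R\leq K2^{w-j}$.

Summing over the classes of $A$, we obtain the cost
\begin{align}\label{rule3cost}
\left((b+1)\frac{3b}{\theta}2^{w-j},\ \ 4(b+1)\bar N\right).
\end{align}
For nonnegative integers with $y+z\leq b$, we have $\ln\binom{y+z}{y}=h(y,z)+O(\ln b)$. The function $h$ is homogeneous of degree one, and changing its arguments by $O(1)$ in this range changes it by $O(\ln b)$. Thus, the logarithms of the two entries in \eqref{rule3cost} are $b\rho(x)+O(\ln b)$ and $b\kappa(x)+O(\ln b)$, uniformly in $x$.
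\end{Proof}

The next lemma contains the only numerical computation in the proof. Let
\begin{align}
\tau=0.2349<0.339\ln2=0.23497\ldots
\end{align}

\begin{lemma}[Weighted cost of Rule 3]\label{lemma_numeric}
For all $x\in[\frac12,1]$ and $\lambda\in[0.338,0.512]$,
\begin{align}
F_\lambda(x):=\lambda\rho(x)+(1-\lambda)\kappa(x)\leq\tau.
\end{align}
\end{lemma}

\begin{Proof}
Since $F_\lambda$ is affine in $\lambda$, it suffices to consider the two endpoints. By continuity, we may assume $x<1$. The function $\eta$ is affine, with slope $\eta'=h(0.565,0.435)-h(0.35,0.65)\approx0.037227$. If $y$ and $z$ are positive affine functions of $x$, then
\begin{align}
\frac{d^2}{dx^2}h(y,z)=-\frac{(y'z-yz')^2}{yz(y+z)}\leq0.
\end{align}
Hence, every term of $\rho$ and $\kappa$ is concave. For the first term of $\kappa$,
\begin{align}
\frac{d^2}{dx^2}h(k_x,x-k_x)=-\frac{0.35^2}{k_x(x-k_x)x}\leq-\frac{0.35}{(1-x)x^2}\leq-0.35\cdot\frac{27}{4}.
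\end{align}
As $1-\lambda\geq0.488$, it follows that $F_\lambda''\leq-1$. Therefore, for every $x_0\in(\frac12,1)$,
\begin{align}\label{tangent}
F_\lambda(x)\leq F_\lambda(x_0)+\frac12F_\lambda'(x_0)^2.
\end{align}
The derivatives are
\begin{align}
\rho'(x)&=0.215\ln\frac{1-k_x-j_x}{k_x+j_x}+0.435\ln2-\eta',\\
\kappa'(x)&=-0.35\ln\frac{x}{k_x}+1.35\ln\frac{x}{x-k_x}+0.565\ln\frac{1-k_x}{j_x}-0.215\ln\frac{1-k_x}{1-k_x-j_x}-\eta'.
\end{align}
Table~\ref{table} gives their values at one point for each endpoint. In both rows, $F_\lambda(x_0)<0.2348$ and $|F_\lambda'(x_0)|<0.01$. Thus, \eqref{tangent} gives $F_\lambda(x)<0.23485<\tau$.
\end{Proof}

\begin{table}[h]
\centering
\caption{Values used in Lemma~\ref{lemma_numeric}, each correct to within $10^{-5}$.}
\label{table}
\medskip
\begin{tabular}{|c|c|c|c|c|c|c|c|}
\hline
$\lambda$ & $x_0$ & $\rho(x_0)$ & $\kappa(x_0)$ & $\rho'(x_0)$ & $\kappa'(x_0)$ & $F_\lambda(x_0)$ & $F_\lambda'(x_0)$\\ \hline
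$0.338$ & $0.700$ & $0.23070$ & $0.23670$ & $0.26386$ & $-0.14579$ & $0.23467$ & $-0.00733$\\ \hline
$0.512$ & $0.735$ & $0.23983$ & $0.22943$ & $0.25739$ & $-0.26965$ & $0.23475$ & $0.00019$\\ \hline
\end{tabular}
\end{table}

\subsection{A Rule for Sets of Arbitrary Sizes}\label{sec_all}

We now prove Theorem~\ref{Thm2} by time-sharing. After taking logarithms, dividing by $b$, and omitting the factor $b^{c_0}$, the costs of Rules 1, 2 and 3 are
\begin{align}
(0,\ln\varphi),\qquad(\ln2,0),\qquad(\rho,\kappa),
\end{align}
where $\rho=\rho(x)$ and $\kappa=\kappa(x)$. We claim that a convex combination of the third point with one of the first two has both coordinates at most $\tau$. This is clear if $\rho\leq\tau$ and $\kappa\leq\tau$.

If $\rho>\tau$, give weight $\tau/\rho$ to Rule 3 and the remaining weight to Rule 1. The first coordinate is $\tau$. The second is at most $\tau$ exactly when
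\begin{align}
\Big(1-\frac{\tau}{\ln\varphi}\Big)\rho+\frac{\tau}{\ln\varphi}\,\kappa\leq\tau.
\end{align}
This holds by Lemma~\ref{lemma_numeric}, because $1-\tau/\ln\varphi=0.5118\ldots$

If $\kappa>\tau$, give weight $\tau/\kappa$ to Rule 3 and the remaining weight to Rule 2. The second coordinate is $\tau$. The first is at most $\tau$ exactly when
\begin{align}
\frac{\tau}{\ln2}\,\rho+\Big(1-\frac{\tau}{\ln2}\Big)\kappa\leq\tau.
\end{align}
This holds by Lemma~\ref{lemma_numeric}, because $\tau/\ln2=0.3388\ldots$ The claim follows. For sizes with $a+w<b$, the same conclusion holds for the complemented rules.

Let $m=gb$, and divide $[m]$ into $g$ blocks of size $b$. Partition the subsets of $[m]$ into $(b+1)^g$ classes according to their sizes in all blocks. Fix a class for $A$ and a class for $B$ that contain a nested pair. Then, each block has known sizes $(a,w)$ with $a\leq w$.

Suppose that $g'$ blocks have the same sizes $(a,w)$, and that the convex combination above gives weight $\gamma$ to Rule 3. Apply Rule 3 to $\lfloor\gamma g'\rfloor$ of these blocks, and the other rule of the combination to the rest. The other rule is used on at most $(1-\gamma)g'+1$ blocks, and its costs are at most $2^b$. By part 1 of Lemma~\ref{lemma_ops}, both costs on these $g'$ blocks are at most
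\begin{align}
2^b\left(b^{c_0}e^{\tau b}\right)^{g'}.
\end{align}
There are at most $(b+1)^2$ pairs $(a,w)$. We multiply over these pairs, and then add over the pairs of classes by part 2 of Lemma~\ref{lemma_ops}. This gives a rule on all nested pairs in $[m]$ with
\begin{align}
R,\,C\leq(b+1)^{2g}\,2^{b(b+1)^2}\,b^{c_0g}\,e^{\tau m}.
\end{align}
Therefore,
\begin{align}
\frac{\ln(R+C)}{m}\leq\tau+\frac{(c_0+2)\ln(b+1)}{b}+\frac{\left((b+1)^2+1\right)\ln2}{g}.
\end{align}
Since $\tau<0.339\ln2$, we can choose first $b$ and then $g$ so that the right hand side is below $0.339\ln2$. The rule does not depend on the field, and we only used $|\F|\geq2^b$. This completes the proof of Theorem~\ref{Thm2}.

\section{Converse Proof}\label{sec_converse}

In this section, we prove Theorem~\ref{Thm3}. Fix a rule with cost $(R,C)$. For a nested pair $(A,B)$ with $P=P(A,B)$, define
\begin{align}
J=B\setminus P,\qquad J'=P\setminus A,\qquad Q=A\cup J.
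\end{align}
Then, $A=Q\setminus J$ and $B=Q\cup J'$, so the triple $(Q,J,J')$ determines the pair. The following lemma bounds the number of triples with a given $Q$.

\begin{lemma}[Counting lemma]\label{lemma_count}
For each $Q\subseteq[m]$, at most $R$ sets $J$ and at most $C$ sets $J'$ occur together with $Q$.
\end{lemma}

\begin{Proof}
Let $J'_1,\dots,J'_N$ be the distinct sets $J'$ that occur with $Q$, listed by nondecreasing size. For each $s$, choose a pair $(A_s,Q\cup J'_s)$ that produces $Q$ and $J'_s$, and let $P_s$ be its selected set. For all $s$ and $t$, the pair $(A_s,Q\cup J'_t)$ is nested, because $A_s\subseteq Q$. Hence, by \eqref{cost_C},
\begin{align}
\alpha(A_s,P_s)^Tv(Q\cup J'_t)=\ind{P(A_s,Q\cup J'_t)=P_s}.
\end{align}
This entry is $1$ when $s=t$. If it is nonzero, then $J'_s\subseteq P_s\subseteq Q\cup J'_t$. Since $J'_s$ is disjoint from $Q$, we get $J'_s\subseteq J'_t$, and so $s\leq t$. The $N\times N$ matrix of these entries is triangular with unit diagonal, and it factors through $\F^C$. Thus, $N\leq C$.

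Similarly, list the distinct sets $J_1,J_2,\dots$ that occur with $Q$ by nondecreasing size. Choose a pair $(Q\setminus J_s,B_s)$ that produces $Q$ and $J_s$, with selected set $P_s$. The pair $(Q\setminus J_t,B_s)$ is nested. If $u(Q\setminus J_t)^T\beta(B_s,P_s)$ is nonzero, then $Q\setminus J_t\subseteq P_s$. Since $J_s\subseteq Q$ is disjoint from $P_s$, we get $J_s\subseteq J_t$. The matrix is again triangular with unit diagonal, and it factors through $\F^R$.
\end{Proof}

There are $3^m$ nested pairs and $2^m$ sets $Q$. Lemma~\ref{lemma_count} gives $3^m\leq2^mRC$, which proves Theorem~\ref{Thm3}.

\section{Gap Analysis}

Let $e^*$ be the infimum of $\frac1m\log_2(R+C)$ over all sandwich rules and all finite fields. This is the best exponent that Theorem~\ref{Thm1} can give. Since $R+C\geq2\sqrt{RC}$, Theorems~\ref{Thm2} and \ref{Thm3} imply
\begin{align}
0.292<\frac12\log_2\frac32\leq e^*\leq0.339.
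\end{align}
Thus, a better rule can lower the exponent by less than $0.047$, and it cannot go below half of the exponent in \cite{AN}. For linear schemes in general, the worst-case exponent over each finite field is positive \cite{Khazaei} and, by Corollary~\ref{cor_main}, at most $0.339$. We do not know its value.

\section{Conclusion}

In this paper, we studied the worst-case information ratio of perfect secret sharing for long secrets. We showed that every access structure has a linear scheme with ratio $O(2^{0.339n})$, which improves on the bound $2^{0.496n+o(n)}$ and is exponentially below the optimum $2^{n/2+o(n)}$ for linear schemes with a single field element as the secret. The scheme selects a set between two nested sets, merges the two linear descriptions of this set by an anticommutator, and takes tensor powers over groups of parties of constant size. The selection rule lets the larger set choose where it is copied, and balances the two costs by time-sharing. We also showed that no selection rule gives an exponent below $\frac12\log_2\frac32$. The constants in the ratio and in the length of the secret are very large. Determining the best rule, and reaching the same exponent for short secrets with a nonlinear scheme, are left open.

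\end{document}
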